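\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}

\def\Z{\mathbb{Z}}
\def\Pr{\mathbb{P}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}
\def\TM{\mathsf{M}}
\def\start{\mathsf{start}}
\def\halt{\mathsf{halt}}
\def\full{\mathsf{full}}
\def\dense{\mathsf{dense}}
\DeclareMathOperator{\thk}{th}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The critical probability of bootstrap percolation is uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}

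\begin{document}
\maketitle

\begin{abstract}
Bootstrap percolation models are the monotone two-state cellular automata in which infections never heal. By the universality theorems, one can decide from the rules of a model whether its critical probability $p_c$ on $\Z^d$ is positive. We prove that for $d\ge4$ the value of $p_c$ cannot be computed, even roughly. No algorithm distinguishes models with $p_c\le2/5$ from models with $p_c\ge1/2$, and none approximates $p_c$ within a constant factor. Earlier hardness results concern exponents governing the limit of vanishing density, whereas here a computation has to influence the phase transition in the presence of noise of fixed density. The proof is a reduction from the halting problem, in which a halting computation depins a flat interface.
\end{abstract}

\section{Introduction}
\subsection{Background}
Bootstrap percolation goes back to Chalupa, Leath and Reich~\cite{CLR}. We work in the general setting of Bollob\'as, Smith and Uzzell~\cite{BSU}. An \emph{update family} $\cU$ is a finite collection of finite non-empty subsets of $\Z^d\setminus\{0\}$. Starting from a set $A=A_0$ of \emph{infected} sites, let
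\[A_{t+1}=A_t\cup\{x\in\Z^d:\ x+U\subseteq A_t\text{ for some }U\in\cU\},\qquad [A]=\bigcup_{t\ge0}A_t.\]
Under $\Pr_p$, sites belong to $A$ independently with probability $p$. The \emph{critical probability} is
\[p_c=p_c(\cU)=\inf\{p:\ \Pr_p(0\in[A])=1\}.\]
Its finite-volume counterpart $p_c(n)$ is the least $p$ at which the torus $(\Z/n\Z)^d$ becomes fully infected with probability at least $1/2$.

The qualitative behaviour of these quantities is understood. One has $p_c>0$ exactly when $\cU$ is \emph{subcritical}, meaning that every hemisphere contains an open set of directions $u$ for which the half-space $\{x:\langle x,u\rangle<0\}$ contains no $U\in\cU$. This was proved in~\cite{BSU,BBPS} for $d=2$, and by Balister, Bollob\'as, Morris and Smith~\cite{BBMSsub,BBMSupper} in general (see also~\cite{HS}). In particular, it is decidable whether $p_c>0$.

Hartarsky and Mezei~\cite{HM} asked whether the quantitative behaviour can also be read off from $\cU$. For critical planar models $p_c(n)=(\log n)^{-1/\alpha+o(1)}$ by~\cite{BDMS}, and they showed that the difficulty $\alpha$ is computable, but NP-hard to compute. Balister, Bollob\'as, Morris and Smith have announced that the analogous exponents are uncomputable for supercritical models with $d\ge2$ and critical ones with $d\ge3$; see~\cite[Section~1]{BBMSuniv} for the statement. All these results concern models with $p_c=0$, in the limit $p\to0$.

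For models which do have a phase transition, the natural question is whether it can be located. In the plane, Hartarsky~\cite{H} expressed a closely related threshold through ``critical densities'', and it is suggested in~\cite{HM} that these are too complicated to be computed. To our knowledge, no undecidability result for $p_c$ was known in any dimension. The closest one is due to Salo, Theyssier and T\"orm\"a~\cite{STT}, who proved that almost sure infection is undecidable once monotonicity is dropped. Uncomputable phase diagrams are also known for quantum spin systems~\cite{BCW,PLC}, while the thresholds of Bernoulli percolation on $\Z^d$ are computable~\cite{Hag}.

\subsection{Results}
\begin{thm}\label{th:main}
Let $d\ge4$ and let $0<a<b<1$ be rational numbers with $b^3<a^2$. There is an algorithm which, given a Turing machine $\TM$, outputs an update family $\cU$ on $\Z^d$ with the following properties.
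\begin{itemize}
\item[(i)] If $\TM$ halts on the empty input, then $\Pr_a(0\in[A])=1$, so $p_c\le a$.
\item[(ii)] Otherwise $\Pr_b(0\in[A])<1$, so $p_c\ge b$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor}
The following hold for update families on $\Z^d$, for each $d\ge4$.
\begin{itemize}
\item[(1)] No algorithm approximates $p_c$ with error less than $1/20$, or within any constant factor.
\item[(2)] There is no computable function $n(\cU)$ such that $|p_c(n(\cU))-p_c|\le1/25$ for all $\cU$.
\item[(3)] If ZFC is consistent, there is an explicit family with $p_c\ge1/2$ for which ZFC does not prove $p_c>2/5$.
\end{itemize}
\end{cor}
\begin{proof}
For (1), take $(a,b)=(2/5,1/2)$, respectively $(a,b)=(m^{-4},m^{-3})$ with $m$ large. Then (2) follows, since $p_c(n)$ can be computed to any precision. For (3), let $\TM$ search for a contradiction in ZFC and apply G\"odel's second incompleteness theorem.
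\end{proof}

Since subcriticality is decidable, the problem remains undecidable among subcritical families. Moreover, $p_c$ is the ergodicity threshold of the kinetically constrained model with the same update family~\cite{CMRT}, so that threshold is uncomputable too.

The main obstacle is that at fixed density every finite pattern occurs. This includes large fully infected boxes, which by monotonicity achieve whatever a halting computation could achieve. Nor can a monotone rule prevent two computations from interfering and producing a false answer. Halting therefore cannot make anything possible; it can only make something \emph{cheaper}.

We exploit this as follows. Slice $\Z^4$ into three-dimensional layers, and suppose that one layer is infected. A computation is started by a pattern of $k$ sites, and a column of $n$ such patterns standing on the infected layer has probability $p^{kn}$. If the machine halts, the column turns into a column of infected cubes. Further rules let an infected region pull the one beneath it to $K$ times its own diameter. The column thus creates a terrace of volume about $K^{3n}$, and the interface advances once $p^kK^3>1$. If the machine does not halt, a false answer takes two computations. This costs $p^{2k}$ per layer, except inside the plane occupied by a large older computation. There the cost is still $p^k$, but there is only a factor $K^2$ of room per layer. So the interface should be pinned when $p^kK^2<1$. The exponents $3$ and $2$ account for the condition $b^3<a^2$.

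Several ingredients are classical. Protecting a computation by erosion in additional dimensions is due to Toom~\cite{Toom} and G\'acs and Reif~\cite{GR}. Our decompositions of noise into sparse islands follow~\cite{GR,DRS}, and the passage to a component of prescribed size follows Aizenman and Lebowitz~\cite{AL}. Reducing the halting problem to a property of update families is the approach announced in~\cite{BBMSuniv}.

The family is constructed in Section~\ref{sec:family}, and Section~\ref{sec:sparse} contains two geometric lemmas. The two parts of Theorem~\ref{th:main} are proved in Sections~\ref{sec:halt} and~\ref{sec:nonhalt}.

\section{The update family}\label{sec:family}
A family on $\Z^4$ has the same $p_c$ when viewed in $\Z^d$, so we take $d=4$. A site $x=(z,w)$ has \emph{position} $z\in\Z^3$ and lies in \emph{layer} $w\in\Z$. The \emph{distance} between two sites always means the $\ell^\infty$ distance between their positions. Balls and connectedness in $\Z^3$ refer to the same norm.

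Fix an even integer $h\ge10^6$ so large that $\delta=1/h$ satisfies
\begin{equation}\label{eq:delta}
(1-\delta)(1-100\delta)\log\frac1b>\frac{2+100\delta}{3-4\delta}\log\frac1a ,
\end{equation}
which is possible since $b^3<a^2$. Set $T=h^4$ and $\tau=(1+b)/2$, and fix $J$ with $J(1-a)^J<1-\tau$.

\paragraph{Productions.}
A \emph{production} over a finite alphabet $\Sigma$ is an expression $\sigma\leftarrow(\sigma_1,o_1),\dots,(\sigma_j,o_j)$, with $j\ge1$, symbols $\sigma,\sigma_i\in\Sigma$ and offsets $o_i\in\{-1,0,1\}^2\times\{0\}$. It allows one to place $\sigma$ at $z\in\Z^3$ when each $\sigma_i$ is present at $z+o_i$. The \emph{diagram} $\cD\subseteq\Z^3\times\Sigma$ consists of everything obtainable from the symbol $\start$ at the origin. It lies in the plane $z_3=0$.

We choose productions which build the space-time diagram of $\TM$. The tape at time $t$ occupies the row $\{(i,t+1,0):|i|\le t+1\}$, with end markers at $|i|=t+1$. The symbol $\start$ produces the first row and is never produced itself. Each marker produces the next one. Every other entry is produced from the two or three entries beneath it, with markers read as blanks. Finally, an entry in the halting state produces the symbol $\halt$ through a chain of $T$ further symbols; $\halt$ and all but the first of these are produced only from their predecessor. Thus $\halt$ appears in $\cD$ if and only if $\TM$ halts.

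\paragraph{Parameters.}
Let $k$ be a large integer. Choose disjoint sets $S_\sigma\subset\Z\times\{0\}^3$, with $|S_\start|=k$ and $|S_\sigma|=k^2$ for the other symbols, whose union $S$ is a Sidon set: its non-zero differences are all distinct. The greedy algorithm gives such a set with first coordinates in $[0,|S|^3]$. Put
\[R=3|S|^3,\qquad\rho=3R,\qquad K=\lceil a^{-k/(3-4\delta)}\rceil,\qquad\Lambda=KR^3,\qquad\eta=b^{(1-\delta)k}.\]
Note that $R$ is polynomial in $k$, while $K$ and $1/\eta$ are exponential. By~\eqref{eq:delta}, for large $k$,
\begin{equation}\label{eq:key}
\eta^{1-100\delta}\Lambda^{2+100\delta}\le1,\qquad\text{and in particular}\qquad\Lambda\le\eta^{-1/2}.
\end{equation}
Unless stated otherwise, asymptotic notation refers to $k\to\infty$ with $a,b,\Sigma$ fixed. All our requirements that $k$ be large come from explicit estimates which do not involve the running time of $\TM$. A suitable $k$ is therefore computable from $a$, $b$ and $|\Sigma|$.

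\paragraph{Rules.}
A \emph{segment} consists of $J$ consecutive sites in the first coordinate direction. For $Z\subseteq\Z^4$, let $\thk(Z)$ be the set of sites $x$ such that every segment containing $x$ meets $Z$. The \emph{cube} at $x=(z,w)$ is $Q(x)=(z+[0,R)^3)\times\{w\}$. Its \emph{neighbours} are the $27$ cubes $Q(z+R\xi,w)$ with $\xi\in\{-1,0,1\}^3$.

Let $Z$ be the current infected set. We say that $\sigma$ is \emph{read} at $x$ if $x+S_\sigma\subseteq Z$. A cube $Q$ is \emph{full} if $Q\subseteq Z$, and \emph{dense} if $|Q\cap Z|\ge\tau R^3$. The cube $Q(z,w)$ is \emph{supported} if some neighbour of $Q(z,w-1)$ is dense. The following operations may be applied at any site $x=(z,w)$.
\begin{itemize}
\item[(R1)] \emph{Write} $\sigma$ at $x$, that is, infect $x+S_\sigma$, if for some production of $\sigma$ each $\sigma_i$ is read at position $z+Ro_i$ in all three layers $w-1,w,w+1$.
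\item[(R2)] \emph{Fill} $Q(x)$, that is, infect all of it, if for each $w'\in\{w-1,w,w+1\}$ either some neighbour of $Q(z,w')$ is dense, or $\halt$ is read in layer $w'$ within distance $2R$ of $z$.
\item[(R3)] Fill $Q(x)$ if it is supported and there are integer vectors $\xi^\pm\in[-K,K]\times\{\pm1\}\times[-K,K]$ such that both cubes $Q(z+R\xi^\pm,w)$ are full.
\item[(R4)] \emph{Thicken} $Q(x)$, that is, infect $Q(x)\cap\thk(Z)$, if it is supported and for some $\varepsilon,\varepsilon'\in\{-1,1\}$ both cubes $Q(z+R(\pm1,\varepsilon,\varepsilon'),w)$ are dense.
\end{itemize}
The condition that some operation infects a given site is local, increasing and translation invariant, and it fails for $Z=\varnothing$. Let $\cU$ consist of the minimal sets $Z\subseteq\Z^4\setminus\{0\}$ for which some operation infects the origin. Then $\cU$ is computable from $\TM$, and $[A]$ is the closure of $A$ under (R1)--(R4).

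\section{Sparse coverings}\label{sec:sparse}
A \emph{system} $\cF$ is a list of \emph{groups} of balls in $\Z^3$. The balls of group $g$ have a common radius $\varrho_g\ge1$, and their centres are at mutual distance at least $\lambda_g$, the \emph{spacing}. The \emph{size} of $\cF$ is $\sum_g\varrho_g$ and its \emph{density} is $\sum_g\varrho_g/\lambda_g$. We write $\mu\cF$ for the system with all radii multiplied by $\mu$.

\begin{lem}\label{lem:path}
Let $\cF$ have size $s$ and density $\theta\le1/8$. Consider a finite sequence of points in which some steps, called jumps, have both ends in a ball of $\cF$, different jumps using different balls. If the other steps have total length $f$, then the jumps have total length at most $4s+8\theta f$. Moreover, if $\theta\le1/16$, every connected set covered by $\cF$ has diameter at most $8s$.
\end{lem}
\begin{proof}
Let $j$ be the total length of the jumps. Two balls of group $g$ are at distance at least $\lambda_g/2$, so at most $1+2(j+f)/\lambda_g$ jumps use this group. Hence $j\le2s+4\theta(j+f)$, which gives the first claim. For the second, follow a path in the set. From the current point, choose a ball containing it, and jump to the successor of the last point of the path in that ball (or to the end of the path). Then apply the first claim to $2\cF$ with $f=0$.
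\end{proof}

For $\kappa\ge1$ and a coordinate $\iota$, the \emph{$(\kappa,\iota)$-hull} of a subset of $\Z^3$ is its closure under the following operation: add $z$ if there are points $z^\pm$ of the set within distance $\kappa$ of $z$ such that $\pm(z^\pm_\iota-z_\iota)\ge1$.

\begin{lem}\label{lem:hull}
If $\cF$ has density at most $10^{-3}\kappa^{-2}$ and $\varrho_{g+1}\ge120\kappa\varrho_g$ for all $g$, then the $(\kappa,\iota)$-hull of the union of its balls is covered by $20\kappa\cF$.
\end{lem}
\begin{proof}
Set $\mu=20\kappa$ and let $\Gamma_g$ be the hull of the groups up to $g$. Let $\cG$ consist of the groups before $g$, and assume inductively that $\mu\cG$ covers $\Gamma_{g-1}$. Suppose that some $z\in\Gamma_g\setminus\Gamma_{g-1}$ is farther than $\mu\varrho_g$ from all centres of group $g$, and take such a point added in the fewest rounds.

A point of $\Gamma_g\setminus\Gamma_{g-1}$ outside the balls of group $g$ has at least one of its two predecessors outside $\Gamma_{g-1}$. If it is not covered by $2\mu\cG$, both predecessors are outside $\Gamma_{g-1}$. In particular, $z$ is within distance $\mu\varrho_g+\kappa$ of a centre $c$ of group $g$. By symmetry, assume that $z_\iota\ge c_\iota$. Walk from $z$ through predecessors outside $\Gamma_{g-1}$, taking the $+$ predecessor whenever the current point is not covered by $2\mu\cG$, until a ball of group $g$ is reached. By the choice of $z$, and since $\lambda_g\ge10^3\kappa^2\varrho_g$, this is the ball around $c$.

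Shortcut the visits to balls of $2\mu\cG$ as in the previous proof. We obtain jumps in $3\mu\cG$, of total length $j$, and $n$ other steps, each of which increases coordinate $\iota$. The system $3\mu\cG$ has size at most $\varrho_g$ and density at most $1/(16\kappa)$, so $j\le4\varrho_g+n/2$ by Lemma~\ref{lem:path}. Also $n-j\le\varrho_g$. Thus $n\le10\varrho_g$ and $j\le9\varrho_g$, so $z$ is within distance $\kappa n+j+\varrho_g\le\mu\varrho_g$ of $c$, a contradiction.
\end{proof}

\section{Growth: proof of Theorem~\ref{th:main}(i)}\label{sec:halt}
In this section $\TM$ halts, $p=a$, and the words full, dense and supported refer to $[A]$. We only use the cubes $Q(Rz,w)$, which we call \emph{blocks} and label by $z\in\Z^3$ within each layer. For positive integers $i,j,W,L$, let
\[V(i,j,W)=\big\{z:\ \max(|z_1|,|z_3|)\le\min\big(W,K(z_2+i),K(j-z_2)\big)\big\}\]
and $V(L)=V(L,L,KL)$. The set $V(L)$ is the ball of radius $L$ for the norm $|z_2|+\max(|z_1|,|z_3|)/K$.

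A \emph{thread} of $V(i,j,W)$ is a sequence of its blocks, one for each value of $z_2\in[-i,j]$, with consecutive labels at distance at most $K$. Every block of $V(i,j,W)$ lies on a thread. Any two threads are joined by a sequence of threads in which one block changes at a time: to raise a coordinate function to the maximal admissible one, repeatedly increase it by $1$ where it is smallest among the places where the two differ. Hence (R3) gives the following.

\begin{obs}\label{obs:thread}
If, in some layer, all blocks of $V(i,j,W)$ are supported and one thread is full, then $V(i,j,W)$ is full.
\end{obs}

A block $Q$ is \emph{bad} if $|Q\cap\thk(A\cap Q)|<\tau R^3$. Blocks are bad independently, with probability $o(1)$ by the choice of $J$ and Chebyshev's inequality. In a given layer, call all blocks with $z_2=0$ \emph{lit}. Inductively, call a block $z$ with $z_2>0$ lit if it is not bad and, for some $\varepsilon'\in\{-1,1\}$, both blocks $z+(\pm1,-1,\varepsilon')$ are lit. Proceed symmetrically for $z_2<0$. The \emph{axis} is the line $z_1=z_3=0$.

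\begin{lem}\label{lem:lit}
For any $r\ge1$ consecutive blocks of the axis, the probability that none is lit is at most $(2r)^{-h^2}$.
\end{lem}
\begin{proof}
The unlit blocks lie in the $(1,3)$-hull of the bad ones. Let $d_g=10^{10(3/2)^g}$. All bad blocks have \emph{rank} at least $0$. A block of rank at least $g$ has rank at least $g+1$ if there is another one of rank at least $g$ at a distance in $(d_g,d_{g+1}/10]$. Having rank at least $g$ is determined within distance $d_g/5$, so its probability $\pi_g$ satisfies $\pi_{g+1}\le d_{g+1}^3\pi_g^2$. Hence $d_g^9\pi_g\le(d_0^9\pi_0)^{2^g}$, and all ranks are almost surely finite.

The blocks of rank exactly $g$ are covered by a group of radius $d_g$ and spacing $d_{g+1}/10$. By Lemma~\ref{lem:hull}, these groups, dilated by $20$, cover the unlit blocks. Suppose that our $r$ blocks are unlit, and let $g$ be the last group meeting them. Then $r\le400d_g$ by Lemma~\ref{lem:path}, and there is a block of rank $g$ within distance $420d_g$ of the first of them. The probability of this is at most $\sum_{g:\,400d_g\ge r}d_g^9\pi_g$. Since $\pi_0=o(1)$, each term is at most $2^{-g-1}(800d_g)^{-h^2}$.
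\end{proof}

The next lemma is the pulling mechanism described in the introduction.

\begin{lem}\label{lem:pull}
Let $2\le L\le i,j\le\min(W,KL/4)$ and $W\le K\min(i,j)$. Suppose that $V(i,j,W)$ is full in layer $w-1$, that $V(L)$ is full in layers $w$ and $w+1$, and that $(0,-i,0)$ and $(0,j,0)$ are lit in layer $w+1$. Then $V(i+1,j+1,W+1)$ is full in layer $w$.
\end{lem}
\begin{proof}
The pyramid $\{z:\ z_2\ge0,\ \max(|z_1|,|z_3|)\le j-z_2\}$ lies in $V(i,j,W)$, and its base lies in $V(L)$. We claim that if $z$ is in the pyramid and is lit in layer $w+1$, then $z$ is dense in layer $w+1$ and all its neighbours are full in layer $w$. Indeed, if $z_2>0$, then by induction on $z_2$ the block $z$ is full in layer $w$ and (R4) applies to it in layer $w+1$. As it is not bad, it is dense there. So, whether or not $z_2=0$, it is dense in all three layers, and (R2) fills its neighbours in layer $w$.

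Follow lit blocks from $(0,j,0)$ down to $z_2=\lceil L/4\rceil$, and continue to the origin inside $V(L)$ with steps of length at most $K$. Do the same from $(0,-i,0)$, and add the blocks $(0,j+1,0)$ and $(0,-i-1,0)$. This gives a thread of $V(i+1,j+1,W+1)$ which is full in layer $w$. Since $W\le K\min(i,j)$, every block of that set has a neighbour in $V(i,j,W)$, so Observation~\ref{obs:thread} applies.
\end{proof}

In the rest of this section $k$ is fixed, and constants may depend on $k$ and on the run of $\TM$.

\begin{lem}\label{lem:terrace}
For every $w$ and all large $N$, there is an event of probability at least $1-N^{-2}$, determined by the layers above $w$, on which the following holds. If $V(N)$ is full in layer $w$, then $V(\lfloor N/20\rfloor)$ is full in layer $w+1$.
\end{lem}
\begin{proof}
Let $(o,\halt)\in\cD$ be obtained in $\vartheta$ rounds of productions, and let $n$ be minimal with $(K/16)^{n-1}\ge N$. For a power of two $r$, say that $z$ is \emph{$r$-good} in a layer if, with the origin moved to $z$, both halves of the axis contain a lit block at a distance in $[r,2r)$. This event is increasing and is determined by the blocks within distance $2r$ of $z$. We look for $z\in V(\lfloor N/20\rfloor)$ such that
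\begin{itemize}
\item $A$ contains $(R(z-o),w+m)+S_\start$ for $1\le m\le n+1+\vartheta$;
\item $z$ is $r$-good in layers $w+1,\dots,w+n$ for all $r\le N$.
\end{itemize}
By Lemma~\ref{lem:lit}, with probability $1-O(N^{4-h})$ the conditions with $r>N^\delta$ hold for all such $z$ at once. By Lemma~\ref{lem:lit} and the Harris inequality, a given $z$ satisfies the remaining conditions with probability at least $a^{k(n+1+\vartheta)}2^{-n}=\Omega(N^{-3+7\delta/2})$, because $2a^{-k}\le(K/16)^{3-7\delta/2}$. These events are independent for $\Omega(N^{3-3\delta})$ points $z$ at mutual distance at least $5N^\delta$. So a suitable $z$ exists with the required probability.

Now let $V(N)$ be full in layer $w$. Each round of productions can be carried out by (R1), losing only the top layer. Hence $\halt$ is read at position $Rz$ in layers $w,\dots,w+n+1$. By (R2) and Observation~\ref{obs:thread}, applied from the bottom up, $z+V(2)$ is full in layers $w+1,\dots,w+n$.

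Let $L_m$ be the largest integer $L\le N/2$ such that $z+V(L)$ is full in layer $w+m$. Thus $L_0=\lfloor N/2\rfloor$, and $L_m\ge2$ for $m\le n$. Let $1\le m<n$ and $L=\min(L_m,L_{m+1})$. If $r$ is a power of two with $2r\le\min(L_{m-1},KL/4)$, then $L_m\ge r$. This is trivial if $r<L$, and otherwise follows from Lemma~\ref{lem:pull} with $i,j\in[r,2r)$ and $W=Kr$. Consequently,
\[L_m\ge\min(L_{m-1}/4,\ KL_{m+1}/16).\]
If $L_1<L_0/4$, then $L_1\ge KL_2/16$, so $L_2<L_1/4$, and so on. This leads to $L_1\ge(K/16)^{n-1}\ge N$, which is absurd. Hence $L_1\ge N/10$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(i)]
Let $N$ be large and $N_w=N+\lfloor w/K\rfloor$. Set $j_{-1}=4N$. For $w\ge0$, let $j_w$ be the largest $j\le\min(j_{w-1}+1,4N_w)$ such that $(0,j,0)$ is lit in layer $w+2$. Define $i_w$ in the same way on the negative half of the axis.

By Lemma~\ref{lem:lit}, the losses $\min(j_{w-1}+1,4N_w)-j_w$ are dominated by i.i.d.\ variables with mean less than $1/4$ and finite eighth moment. Suppose that $j_{w'}<2N_{w'}$, and let $w\le w'$ be the last time at which the minimum equals $4N_w$. Then the losses at times $w,\dots,w'$ add up to at least $N_w+(w'-w)/2$. By Markov's inequality for the eighth central moment, this has probability $O((N_w+w'-w)^{-4})$. Summing over $w,w'$, we see that with probability tending to $1$ as $N\to\infty$ we have $i_w,j_w\ge2N_w$ for all $w$. The same is true of the event that, for all $w\ge0$, the events of Lemma~\ref{lem:terrace} occur with parameters $(w,N_w)$ and $(w+1,\lfloor N_w/20\rfloor)$.

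All this is independent of layer $0$, so with some probability $c>0$ it occurs and, in addition, the blocks of $V(4N)$ in layer $0$ are contained in $A$. We claim that $V(i_w,j_w,KN+w)$ is then full in layer $w$ for every $w\ge0$. If this holds for $w$, then $V(N_w)$ is full in layer $w$, so $V(\lfloor N_w/400\rfloor)$ is full in layers $w+1$ and $w+2$. Lemma~\ref{lem:pull} then gives the claim for $w+1$.

Every finite set has a translate inside the union over $w$ of the blocks $V(N_w)$ of layer $w$. Hence every finite set is contained in $[A]$ with probability at least $c$. So $\Pr_a([A]=\Z^4)\ge c$, and this probability equals $1$ by ergodicity.
\end{proof}

\section{Pinning: proof of Theorem~\ref{th:main}(ii)}\label{sec:nonhalt}
In this section $\TM$ does not halt and $p=b$. We first dominate the dynamics by a process which records the operations performed. We then show that wide structures in this process force a hierarchical arrangement of the initial noise (Proposition~\ref{prop:root}), and finally that such arrangements are rare (Proposition~\ref{prop:count}).

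\subsection{Nodes}
A site $x$ is a \emph{seed} if all but at most $T$ sites of $x+S_\start$ lie in $A$. It is a \emph{defect} if one of the following holds:
\begin{itemize}
\item all but at most $T$ sites of $x+S_\sigma$ lie in $A$, for some $\sigma\ne\start$;
\item $|A\cap Q(x)|\ge\tau R^3-T|S|$;
\item $Q(x)\setminus A$ does not contain more than $T|S|$ disjoint segments.
\end{itemize}
Both notions depend only on $A\cap Q(x)$, and $x$ is a defect with probability $e^{-\Omega(k^2)}$. Let $X$ consist of the seeds, together with all sites which have a defect within distance $T$, in their own layer or the one below.

\begin{lem}\label{lem:noise}
If a finite set $F$ has at most $3T^2$ sites in each layer, then $\Pr_b(F\subseteq X)\le\eta^{|F|}$.
\end{lem}
\begin{proof}
Distinct translates of $S_\start$ share at most one site. So $j\le3T^2$ given sites of a layer are all seeds with probability at most $(k^Tb^{k-3T^2-T})^j\le(\eta/4)^j$. Call layer $w$ spoiled if it contains a defect within distance $T$ of a site of $F$ in layer $w$ or $w+1$. This has probability at most $(\eta/4)^{6T^2}$. There are at most $4^{|F|}$ possibilities for the set of spoiled layers. Each spoiled layer accounts for at most $6T^2$ sites of $F$, namely those in it and in the next layer, and the remaining sites must be seeds. The lemma follows, as layers are independent.
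\end{proof}

A \emph{node} is either a \emph{symbol node} $(x,\sigma)$ with $\sigma\in\Sigma$, or a \emph{cube node} $(x,\full)$ or $(x,\dense)$. The \emph{class} of a symbol node is its position modulo $R$. The \emph{initial} nodes are $(x,\start)$ for each seed $x$ and $(x,\full)$ for each defect $x$; we also call these nodes seeds and defects. A layer is \emph{hot} at $z$ if, within distance $\rho$ of $z$, it contains a cube node, or a $\halt$ node, or symbol nodes of more than $T$ classes. New nodes at $x=(z,w)$ are generated as follows.
\begin{itemize}
\item[(N1)] $(x,\sigma)$, if for some production of $\sigma$, every $i$ and every $w'\in\{w-1,w,w+1\}$, layer $w'$ contains the node $\sigma_i$ at position $z+Ro_i$ or a cube node within distance $2R$ of $z$.
\item[(N2)] $(x,\full)$, if layers $w-1,w,w+1$ are all hot at $z$.
\item[(N3)] $(x,\full)$, if layer $w-1$ has a cube node within distance $\rho$, and layer $w$ has $\full$ nodes at positions $z^\pm$ within distance $K\rho$ such that $\pm(z_2^\pm-z_2)\ge1$.
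\item[(N4)] $(x,\dense)$, if layer $w-1$ has a cube node within distance $\rho$, and layer $w$ has cube nodes at positions $z^\pm$ within distance $\rho$ such that $\pm(z_1^\pm-z_1)\ge1$.
\end{itemize}

\begin{lem}\label{lem:dom}
If $Q(x)\subseteq[A]$, then there is an initial or generated $\full$ node in the layer of $x$, within distance $R$ of $x$.
\end{lem}
\begin{proof}
Apply (R1)--(R4) one at a time, starting from $A$. We show by induction that whenever (R$i$) is applied at $x$, rule (N$i$) applies at $x$.

Suppose that symbols of more than $T$ classes have been written in the layer of some site $x'$, within distance $R$ of it. Since (N1) applied to each of them, (N2) generates $(x',\full)$. Otherwise, written symbols cover at most $T|S|$ sites of $Q(x')$. Moreover, two distinct translates of $S$ modulo $R$ share at most one point, so written symbols cover at most $T$ sites of $x'+S_\sigma$, unless $\sigma$ itself was written at $x'$. Note also that thickening never infects the first site of an uninfected segment. By the definition of seeds and defects, we obtain the following, with all nodes in the layer of $x'$.
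\begin{itemize}
\item If $\sigma$ is read at $x'$, there is the node $(x',\sigma)$ or a cube node at distance less than $R$.
\item If $Q(x')$ is dense, there is a cube node at distance less than $R$.
\item If $Q(x')$ is full, there is a $\full$ node at distance less than $R$.
\end{itemize}
These statements turn the hypothesis of (R$i$) into that of (N$i$), and the last one gives the lemma.
\end{proof}

\subsection{Contexts and shadows}
A \emph{context} is an element $y$ of $\Z^3\cup\{\varnothing\}$. For $y\in\Z^3$, the \emph{$y$-legal} nodes are $((y+Rz,w),\sigma)$ with $(z,\sigma)\in\cD$ and $w\in\Z$. They form a single class, have third coordinate $y_3$, and include no $\halt$ node. This is where we use that $\TM$ does not halt. No node is $\varnothing$-legal.

Let $I$ be a finite set of initial nodes. The process $\cP(y,w_0,I)$ applies (N1)--(N4) in layers $w\ge w_0$, starting from $I$, all $y$-legal nodes and all possible nodes of layer $w_0-1$. From now on, the \emph{nodes of the process} are only its illegal nodes in layers $w\ge w_0$. For each of them which is not in $I$, fix one way of generating it from earlier ones, and call the nodes of the process used in this its \emph{parents}. Within a process, only the nodes in $I$ are called initial. As $\cD$ is closed under productions, a non-initial node has the following properties.
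\begin{itemize}
\item It has a parent in its own layer and, unless it lies in layer $w_0$, one in the layer below.
\item If it comes from (N1) or (N2), it also has a parent in the layer above.
\item Its parents are within distance $\rho$, except for those in its own layer in (N3). In that case the lower parent is a cube node.
\end{itemize}

The \emph{shadow} of a node at $(z,w)$ on layer $w-m$, for $m\ge0$, is the ball around $z$ of radius $(m+2)\rho$ for a symbol node, and $(m+2K)\rho$ for a cube node. A \emph{stage} is a finite set of nodes of the process which can be built by successively adding
\begin{itemize}
\item a non-initial node whose parents have all been added, or
\item an initial node which lies in layer $w_0$, or whose position is in the shadow of an already added node on the layer just below its own.
\end{itemize}
The union of two stages is a stage. The next lemma says that structures floating above layer $w_0$ may be ignored until they are reached from below.

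\begin{lem}\label{lem:ground}
Every node of the process in layer $w_0$ belongs to a stage.
\end{lem}
\begin{proof}
Call a node grounded if it belongs to a stage. Call it reached if it lies in layer $w_0$, or if its position is in the shadow of a grounded node on the layer just below its own. We show, by induction on the order of generation, that reached nodes are grounded. This is clear for initial nodes. The lower parents of any other reached node are reached, since shadows widen by $\rho$ per layer, so they are grounded. The parents in its own layer lie in layer $w_0$ or have their positions in the shadow of a lower parent, so they are grounded too. Finally, the upper parents are within distance $2\rho$ of a parent in its own layer, so they are grounded as well.
\end{proof}

Given a stage and $w\ge w_0$, let $E_w\subset\Z^3$ be the union of the shadows of its nodes on layer $w$. A node of the stage is \emph{over} a connected component $C$ of $E_w$ if it lies in layer $w$ or higher and its position is in $C$. The parents of such a node are also over $C$, unless they lie in layer $w-1$. We call $C$ \emph{light} if there are fewer than $T$ initial nodes over it and none of them is a defect.

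A site $x\in X$ in layer $w$ is \emph{heavy} if it belongs to a set of $T$ sites of $X$, called a \emph{witness}, which lie within distance $R^2$ of $x$ and in layers $w,\dots,w+T-1$. A \emph{root} of $C$ is a heavy site of layer $w$, within distance $T$ of a node of $I$, whose position is in $C$ and differs from $y$. Set $r_*=3T^2\rho$.

\begin{lem}\label{lem:light}
A light component has diameter at most $r_*$ and has a seed over it in layer $w$. The nodes over it are symbol nodes other than $\halt$, from fewer than $T$ classes. Every other component has a root.
\end{lem}
\begin{proof}
From a node over a component, parents in its own layer lead to an initial node over that component. An initial node above layer $w$ is in the shadow of an earlier node over the component, at most one layer lower. So the layers containing nodes over a component form an interval starting at $w$, and each contains an initial node over it.

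Fix $C$ and build the stage one node at a time. We prove the first two assertions for the components inside $C$ by induction, for as long as all of them are light. Suppose that a non-initial node over $C$ is added. It does not come from (N3) or (N4), as there are no cube nodes over $C$ yet. So the shadows of its parents in layer $w$ or higher contain its position, and these parents are over one light component. Including the legal class, at most $T$ classes are available, so the node does not come from (N2). It is therefore a symbol node, of the same class as a parent in its own layer, and its shadow is contained in that of an upper parent. It is not $\halt$, for otherwise upper parents would lead to a node $T$ layers higher. Consequently, each light component is the union of the shadows of fewer than $T$ seeds, each of radius at most $(T+1)\rho$, and every class over it is that of one of these seeds.

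If $C$ is not light, the first non-light component $C'\subseteq C$ is thus created by adding an initial node $x$, in a layer below $w+T$. If $x$ is a seed, then $C'$ has diameter at most $3r_*\le R^2$. The lowest $T$ seeds over it witness that one of them, in layer $w$, is heavy. Its position is not $y$, because it is illegal. If $x$ is a defect, all sites of its layer within distance $T$ belong to $X$. When $x$ is in layer $w$, one of them is a root. Otherwise, $x$ was added over a light component, and a seed of that component in layer $w$ is a root.
\end{proof}

\subsection{Levels}
Set $r_i=\Lambda^{i+1}$ and $\ell_i=(i+2)^2\Lambda^5r_i$. We define sets $B_0^y\supseteq B_1^y\supseteq\cdots$, which depend only on $X$ and the context $y$.

\begin{defn}\label{def:levels}
The set $B_0^y$ consists of the heavy sites whose position is not $y$. Let $x\in B_i^y$ lie in layer $w$. Call a layer \emph{occupied} if it contains a site of $B_i^y$ within distance $\ell_i$ of $x$. Call it \emph{doubly occupied} if, for every context $y'$, it contains a site of $B_i^{y'}$ within that distance. Then $x\in B_{i+1}^y$ if one of the following holds.
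\begin{itemize}
\item[(a)] Layer $w$ contains a site of $B_i^y$ whose distance from $x$ is in $(r_i,\ell_i]$.
\item[(b)] We have $y\ne\varnothing$ and $|x_3-y_3|\le\ell_i$, and layer $w+1$ is occupied.
\item[(c)] For some $1\le m\le h$, layers $w+1,\dots,w+m$ are occupied, and either $m=h$ or layer $w+m$ is doubly occupied.
\end{itemize}
\end{defn}

Apart from the merging in (a), gaining a level thus takes one layer near the plane of the context, and elsewhere either a doubly occupied layer or $h$ layers. An immediate induction gives the following.

\begin{obs}\label{obs:far}
If $y\ne\varnothing$ and $|x_3-y_3|>\sum_{g<i}\ell_g$, then $x\in B_i^y$ if and only if $x\in B_i^\varnothing$.
\end{obs}

\begin{prop}\label{prop:root}
At any stage of any process $\cP(y,w_0,I)$, every component $C$ of $E_w$ of diameter at least $r_i$ has a root in $B_i^y$.
\end{prop}
\begin{proof}
For $i=0$ this follows from Lemma~\ref{lem:light}. Assume the statement up to $i$, and let $C$ have diameter at least $r_{i+1}$. When a node is added, the radius of its shadow on layer $w$ is at most $2K\rho$, or exceeds that of an earlier shadow in its component by at most $(2K+1)\rho$. Passing to an earlier stage and a component inside $C$, we may therefore assume that the diameter of $C$ is between $r_{i+1}$ and $4r_{i+1}$. By induction, $C$ has a root $x\in B_i^y$. Suppose that $x\notin B_{i+1}^y$. We will cover $C$ by a system which is too small.

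\emph{Choice of contexts.} If $y\ne\varnothing$ and $|x_3-y_3|\le\ell_i$, put $m=1$ and $y^1=y$. Otherwise, no legal node is used to generate a node over $C$. In this case let $w+m$ be the first unoccupied layer above $w$. As (c) fails, $m\le h$ and none of the layers $w+1,\dots,w+m$ is doubly occupied. In both cases we obtain contexts $y^1,\dots,y^m$, with $y^m=y$, such that
\begin{equation}\label{eq:empty}
\text{layer $w+j$ has no site of $B_i^{y^j}$ within distance $\ell_i$ of $x$.}
\end{equation}
Let $I'$ be the set of initial nodes over $C$. By monotonicity, every node over $C$ in layer $w+j$ or higher is $y^j$-legal or is a node of $\cP(y^j,w+j,I')$. By Lemma~\ref{lem:ground}, some stage of this process contains all the $y^j$-illegal nodes over $C$ in layer $w+j$. Let $E^j$ be the union of the shadows of that stage on layer $w+j$. Also let $E^*=E_{w+m}\cap C$, which is a union of components of $E_{w+m}$.

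\emph{The systems.} Put $y^0=y$. For $0\le j\le m$ and $g<i$, take a maximal set of sites of $B_g^{y^j}\setminus B_{g+1}^{y^j}$ in layer $w+j$ at mutual distance greater than $r_g$. By (a), they have spacing $\ell_g$. The balls of radius $2r_{g+1}$ around them form group $g$ of a system $\cF_j$, which has size $O(r_i)$ and density at most $2\Lambda^{-4}$.

For $j\ge1$, the system $\cF_j$ covers every non-light component of $E^j$. Indeed, its roots are within distance $\ell_i$ of $x$, so by~\eqref{eq:empty} the largest $g$ for which it has a root in $B_g^{y^j}$ is less than $i$. By induction its diameter is less than $r_{g+1}$. In the same way, $\cF_m$ covers the non-light components of $E^*$.

A site of $X$ which is not heavy has fewer than $T$ sites of $X$ in its own layer within distance $R^2$. So the non-heavy sites of $X$ in layers $w,\dots,w+m$ can be split into $(h+1)T$ sets of spacing $R^2$. Let $\cG$ be the system of balls of radius $2r_*$ around them, together with single balls of radius $2r_i$ around $x$ and around those $y^j$ which are positions. As (a) fails for $x$, and by~\eqref{eq:empty}, the systems $\cG,\cF_0,\dots,\cF_m$ cover the $2r_*$-neighbourhood of every seed over $C$ in these layers.

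\emph{Cube nodes.} A cube node over $C$ in layer $w+j$, with $1\le j\le m$, is over a non-light component of $E^j$, so it is covered by $\cF_j$. Now consider layer $w$. A defect over $C$ is within distance $1$ of a site of $B_0^{y^1}$ in layer $w+1$, so it is covered by $\cF_1$. If a node over $C$ comes from (N2), then layer $w+1$ is hot at its position $z$. The $y^1$-illegal nodes responsible include a cube node, a $\halt$ node or nodes of $T$ classes, and their shadows all contain $z$. So $z$ lies in a non-light component of $E^1$ and is again covered by $\cF_1$. The other $\full$ nodes over $C$ in layer $w$ lie in the $(K\rho,2)$-hull of these two kinds, and the $\dense$ nodes lie in the $(\rho,1)$-hull of the $\full$ ones. Applying Lemma~\ref{lem:hull} twice, we see that all are covered by $400K\rho^2\cF_1$.

\emph{Conclusion.} The shadow of a non-initial symbol node is contained in that of an upper parent. Hence $C$ is the union of the $m\rho$-neighbourhood of $E^*$ and the shadows of the seeds and cube nodes over $C$ in layers $w,\dots,w+m-1$. Each light component of $E^*$ is within distance $r_*$ of a seed over $C$ in layer $w+m$. It follows that $C$ is covered by $\cG$, $2\cF_0,\dots,2\cF_m$ and $800K\rho^2\cF_1$. Together these have density $o(1)$ and size $O(KR^2r_i)=o(r_{i+1})$, uniformly in $i$. This contradicts Lemma~\ref{lem:path}.
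\end{proof}

\subsection{High levels are rare}
We descend many levels at a time. For $n\ge0$ put $\Delta_n=20h(n+1)$, and let
\begin{gather*}
s_0=0,\qquad s_{n+1}=s_n+\Delta_n+10(n+1),\qquad t_0=T,\qquad t_{n+1}=t_n+\Delta_n,\\
M_n=\Lambda^{s_n+10(n+1)},\qquad L_n=M_n\Lambda^{-(n+1)}.
\end{gather*}
One checks directly that $t_n$ is even and
\begin{equation}\label{eq:scales}
\delta t_n\ge100\Delta_n,\qquad\sum_{i<s_n}\ell_i\le L_n\le M_n\le L_{n+1},\qquad M_{n+1}/M_n\le\Lambda^{(1+\delta)\Delta_n}.
\end{equation}

\begin{lem}\label{lem:ladder}
Let $x\in B^y_{s_{n+1}}$ lie in layer $w$. Within distance $L_{n+1}$ of $x$ there is a \emph{ladder}: for some $0\le m\le h\Delta_n$, it has a \emph{main site} from $B^y_{s_n}$ in each of the layers $w+1,\dots,w+m$, and it is of one of two types.
\begin{itemize}
\item \emph{Forked:} it has one more site of $B^y_{s_n}$ in layer $w+m$, at distance greater than $M_n$ from the main site there (from $x$, if $m=0$).
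\item \emph{Straight:} $m\ge\Delta_n$. Moreover, if $y=\varnothing$, then at least $\Delta_n-m/h$ of the main sites $(z,w')$ are accompanied by a \emph{second site} from $B^z_{s_n}$ in layer $w'$.
\end{itemize}
\end{lem}
\begin{proof}
Apply Definition~\ref{def:levels} for $i=s_{n+1}-1,\dots,s_{n+1}-\Delta_n$ in turn, starting at $x$. In cases (b) and (c), record a site of $B_i^y$ in each of the occupied layers provided, and move to the highest one. If (a) occurs, we stop with a forked ladder, since $r_i\ge M_n$. If it never does and $y=\varnothing$, all but at most $m/h$ of the steps end in a doubly occupied layer. There we take $y'=z$ to get the second site.
\end{proof}

A second site always differs from the main site it accompanies. Its context is the position of that main site, and the patterns below record this, so that we never pay for choosing the context.

\begin{defn}
An \emph{$n$-pattern} $\Pi$ consists of a grid partitioning $\Z^3$ into cubic \emph{cells} of side $M_n$, and a finite set of \emph{marks}. Each mark has a cell and a layer, and is \emph{primary} or \emph{secondary}. There is at most one mark of each kind for each cell and layer. Primary marks have context $\varnothing$. A secondary mark has either a context or a \emph{pointer} to a primary mark in the same or a lower layer.

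The pattern \emph{occurs} if one can assign distinct sites to its marks so that each site lies in the prescribed layer and cell, is at distance greater than $2L_n$ from all other cells, and belongs to $B^y_{s_n}$. Here $y$ is the context of the mark, or the position of the site to which it points.

For a cell, let $Y$ be the set of layers of its marks and $O$ the set of layers of its primary marks. The \emph{weight} of $\Pi$ is
\[\Psi(\Pi)=\#\{\text{primary}\}+(1-\delta)\#\{\text{secondary}\}+\delta\sum_{\text{cells}}\big(|Y+[0,t_n)|+|O+[0,t_n)|\big).\]
\end{defn}

\begin{prop}\label{prop:count}
An $n$-pattern $\Pi$ occurs with probability at most $\eta^{\alpha_n\Psi(\Pi)}$, where $\alpha_n=1-20\delta+2^{1-n}\delta$.
\end{prop}
\begin{proof}
\textbf{Base.} For $n=0$ we only use that the sites are distinct and heavy. Different cells are then independent, so consider one cell, with $c$ marks. Choose a witness for each site, and a maximal family of marks whose witnesses are disjoint. Let $j$ be its cardinality and $q=\max(c,Tj)$. Every mark is fewer than $T$ layers from a chosen mark whose site is within distance $2R^2$ of its own. Hence $|Y+[0,T)|\le3Tj$ and $\Psi\le(1+6\delta)q$.

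The sites of the marks and the chosen witnesses form a subset of $X$ with at least $q$ elements, at most $3T^2$ per layer. Given the family, there are at most $M_0^{3j}R^{7(c+Tj)}\le\eta^{-\delta q}$ possibilities for this set, since $M_0^3\le\eta^{-15}$ by~\eqref{eq:key}. There are at most $2^c\le\eta^{-\delta c}$ families. Lemma~\ref{lem:noise} now bounds the probability by $\eta^{(1-8\delta)\Psi}$.

\medskip\noindent\textbf{Step.} Let $\Pi$ be a non-empty $(n+1)$-pattern which occurs, and write $t=t_n$, $\Delta=\Delta_n$. We construct an $n$-pattern $\Pi'$ which occurs, bound its weight from below, and sum over the possibilities.

\emph{Candidates.} A \emph{top} of a set of layers is an element such that none of the next $t/2$ layers is in the set, and a \emph{bottom} is defined symmetrically. There are as many bottoms as tops. In each cell, at each top of $O$, take the ladder of the primary mark there. At each top of $Y$, take the ladder of one of the marks there, omitting any second sites. We call these $O$-ladders and $Y$-ladders, and let $v$ and $u$ be their respective total numbers. Ladders have height at most $h\Delta\le t/4$.

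The \emph{candidates} are the marks of $\Pi$ and the sites of the ladders, listed with repetitions, each with its context or pointer. A second site points to its main site. There are at most $6$ candidates for each cell and layer. The \emph{targets} are the primary marks of $\Pi$ and the main sites of $O$-ladders. There is at most one target for each cell and layer, and all pointers lead to targets. For each cell, let $\hat Y$ be the set of layers of its candidates and $\hat O$ the set of layers of its targets. In total, these sets have at most $u$ and $v$ bottoms respectively.

\emph{The new pattern.} Consider $\lfloor\Lambda^{n+1}/4\rfloor$ grids of mesh $M_n$, shifted by consecutive multiples of $(4L_n,4L_n,4L_n)$, and call their cells \emph{subcells}. A candidate is \emph{exposed} if it is within distance $2L_n$ of a subcell other than its own. This happens for at most three of the grids. So we can fix a grid for which the proportion of exposed candidates is at most $\varepsilon=13\Lambda^{-(n+1)}$. By~\eqref{eq:scales}, candidates from different cells lie in different subcells.

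A candidate is \emph{guided} if its context is a position, given directly or by a pointer, and the third index of the subcell of that position differs by at most one from that of its own subcell. Otherwise it is \emph{free}. By Observation~\ref{obs:far} and~\eqref{eq:scales}, free candidates belong to $B^\varnothing_{s_n}$.

For each subcell and layer, make one free candidate primary if there is one, giving priority to the target. Then make one candidate secondary if there is one whose site is not that of the primary mark; it keeps its context or pointer. Call the result $\Pi''$. Delete its exposed marks, replacing pointers to them by their positions. This gives an $n$-pattern $\Pi'$ which occurs. Each deletion lowers the weight by at most $1+2\delta t\le t$.

\emph{The weight.} Order the candidates by layer, with targets first in each layer. A candidate is \emph{opening} if there is no earlier candidate in its subcell, in its own layer or fewer than $t$ layers below. Let $u'$ be the number of opening candidates and $v'$ the number of free ones among them. Let $Y'',O''$ be the sets of layers for $\Pi''$, and put
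\[e_Y=\sum_{\text{subcells}}|Y''+[0,t)|-\sum_{\text{cells}}|\hat Y+[0,t)|\ge0.\]
Define $e_O\ge0$ likewise from $O''$ and $\hat O$. If $f$ is the number of forked ladders, we claim that
\begin{equation}\label{eq:excess}
e_Y\ge(u'-u)t/2,\qquad e_O\ge(v'-v)t/2,\qquad e_Y+e_O\ge ft/4.
\end{equation}

For the first inequality, remove from the set $Y''+[0,t)$ of each subcell the $t/2$ layers starting at each of its opening candidates. These intervals are disjoint. Given a cell and $w'\in\hat Y+[0,t)$, let $w$ be the least element of $\hat Y$ with $w'\in[w,w+t)$. Fix a candidate of the cell in layer $w$, depending only on $w$. Its subcell has no opening candidate in layers $w+1,\dots,w+t-1$. So $w'$ remains in the set of that subcell, unless $w'<w+t/2$ and $w'$ lies in a removed interval containing $w$. In that case $w$ is a bottom of $\hat Y$, by its minimality. Thus, after restoring at most $u$ intervals in total, the subcells still cover every set $\hat Y+[0,t)$. This proves the first inequality. The second is proved in the same way, using free opening candidates and targets. For the third, a fork makes two different subcells cover the same $t$ layers, and the forks of two $Y$-ladders, or of two $O$-ladders, in one cell are at least $t/4$ layers apart.

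In the first two terms of $\Psi(\Pi)$, a layer of a cell contributes $1-\delta$ for being in $Y$, a further $\delta$ for being in $O$, and a further $1-\delta$ for having two marks. In $\Psi(\Pi'')$, its subcells together contribute at least these amounts for its being in $\hat Y$, being in $\hat O$, and having a target and a candidate at another site. So a straight $Y$-ladder gains at least $(1-\delta)\Delta$ in the first of these contributions. A straight $O$-ladder of height $m$ gains at least $\delta m+(1-\delta)(\Delta-m/h)\ge(1-\delta)\Delta$ in the other two. Replacing $t_{n+1}$ by $t$ loses at most $\delta\Delta(u+v)$. Hence
\[\Psi(\Pi'')\ge\Psi(\Pi)+(1-2\delta)\Delta(u+v)-\Delta f+\delta(e_Y+e_O).\]
Since $\delta t\ge100\Delta$, by~\eqref{eq:excess} one quarter of the last term cancels $\Delta f$. Another quarter allows us to replace $u$ and $v$ by $\max(u,u')$ and $\max(v,v')$. Therefore
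\begin{equation}\label{eq:gain}
\Psi(\Pi'')\ge\Psi(\Pi)+5\delta\Delta(u+v)+(1-7\delta)\Delta(u'+v')+\delta e_Y/2.
\end{equation}

\emph{The sum.} We sum $\eta^{\alpha_n\Psi(\Pi')}$ over the following data, which determine $\Pi'$.

First come the grid, the starting mark, height and type of each ladder, the layers of second sites, and the choice of marks among the candidates in each cell and layer containing a ladder site. Elsewhere the choice of marks is forced. There are $2^{O(\Delta(u+v))}\Lambda^{n+1}\le\eta^{-\delta\Delta(u+v)}$ possibilities. This factor is cancelled by the second term on the right of~\eqref{eq:gain}.

Next come the subcells of the candidates, chosen in order, so that the subcell of a candidate's context is already known. There are three cases.
\begin{itemize}
\item A non-opening candidate chooses among the $j$ subcells used by earlier candidates of its cell in the last $t$ layers. The sum of $j-1$ over these candidates is at most $6e_Y$. So the last term of~\eqref{eq:gain} provides each with a factor $2^{1-j}$, and $j2^{1-j}\le1$.
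\item A guided opening candidate has at most $3(M_{n+1}/M_n+1)^2$ choices. The third term of~\eqref{eq:gain} provides it with a factor $\eta^{(1-27\delta)\Delta}\le\Lambda^{-(2+100\delta)\Delta}$, by~\eqref{eq:key}.
\item A free opening candidate has at most $(M_{n+1}/M_n+1)^3$ choices, and receives that factor twice.
\end{itemize}
By~\eqref{eq:scales}, the weighted number of choices is at most $1+\varepsilon$ for each candidate.

Last come the set of exposed candidates and their positions. If there are $c$ candidates, at most $\varepsilon c$ are exposed. Including the loss of weight from deletions, they contribute a factor of at most $(3\varepsilon^{-1}M_{n+1}^3\eta^{-t})^{\varepsilon c}$.

Altogether, by the induction hypothesis, $\Pi$ occurs with probability at most
\[\eta^{\alpha_n\Psi(\Pi)}\,\eta^{-O((n+1)^2)\varepsilon c},\]
with an implied constant independent of $n$ and $k$. Finally, $c\le6\sum_{\text{cells}}|Y+[0,t_{n+1})|\le6h\Psi(\Pi)$. So for large $k$ the second factor is at most $\eta^{-2^{-n}\delta\Psi(\Pi)}$ for every $n$, which completes the induction.
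\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
An $n$-pattern with a single primary mark has weight at least $2\delta t_n\ge200\Delta_n$. The ball of radius $r_{s_{n+1}}\le M_{n+1}$ around the origin can be covered by the admissible parts of $O((M_{n+1}/M_n)^3)\le\eta^{-2\Delta_n}$ cells, taken from various grids. By Proposition~\ref{prop:count}, this ball contains a site of $B^\varnothing_{s_n}$ in layer $0$ with probability at most $\eta^{\Delta_n}$. Hence, with probability at least $1/2$, this happens for no $n$.

On the other hand, suppose that $[A]=\Z^4$. By Lemma~\ref{lem:dom}, there is a $\full$ node in layer $0$ within distance $R$ of every position. Finitely many initial nodes suffice to generate any finite set of these. So, by Lemma~\ref{lem:ground}, at some stage of some process $\cP(\varnothing,0,I)$ the component of the origin in $E_0$ has diameter at least $r_0$. Let this diameter be in $[r_i,r_{i+1})$, and let $s_n\le i<s_{n+1}$. Proposition~\ref{prop:root} gives a site of $B^\varnothing_{s_n}$ in layer $0$ within distance $r_{s_{n+1}}$ of the origin.

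Thus $\Pr_b([A]=\Z^4)\le1/2$, and so $\Pr_b(0\in[A])<1$ by translation invariance.
\end{proof}

\section{Open problems}
Our construction needs three dimensions in each layer, so that (R4) can erode in one direction while bypassing bad blocks in another. It says nothing about $d\le3$, and in particular leaves open the planar setting of~\cite{HM}.

\begin{ques}
Is $p_c$ computable from $\cU$ when $d=2$, or when $d=3$?
\end{ques}

Theorem~\ref{th:main} rules out one algorithm for all families, but not a separate algorithm for each family. For quantum systems a single uncomputable critical point was constructed in~\cite{PLC}.

\begin{ques}
Is there an update family whose critical probability is not a computable real number? Which real numbers are critical probabilities?
\end{ques}

Finally, the size of our gap is limited by the fact that two computations suffice to forge a halting one.

\begin{ques}
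Is it undecidable, for every $\varepsilon>0$, whether $p_c\le\varepsilon$ or $p_c\ge1-\varepsilon$?
\end{ques}

\begin{thebibliography}{99}
\bibitem{AL} M.~Aizenman and J.~L.~Lebowitz, Metastability effects in bootstrap percolation, \emph{J. Phys. A} 21 (1988).
\bibitem{BBMSsub} P.~Balister, B.~Bollob\'as, R.~Morris and P.~Smith, Subcritical monotone cellular automata, arXiv:2203.01917.
\bibitem{BBMSupper} P.~Balister, B.~Bollob\'as, R.~Morris and P.~Smith, The critical length for growing a droplet, arXiv:2203.13808.
\bibitem{BBMSuniv} P.~Balister, B.~Bollob\'as, R.~Morris and P.~Smith, Universality for monotone cellular automata, arXiv:2203.13806.
\bibitem{BBPS} P.~Balister, B.~Bollob\'as, M.~Przykucki and P.~Smith, Subcritical $\cU$-bootstrap percolation models have non-trivial phase transitions, \emph{Trans. Amer. Math. Soc.} 368 (2016).
\bibitem{BCW} J.~Bausch, T.~S.~Cubitt and J.~D.~Watson, Uncomputability of phase diagrams, \emph{Nature Commun.} 12 (2021).
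\bibitem{BDMS} B.~Bollob\'as, H.~Duminil-Copin, R.~Morris and P.~Smith, Universality for two-dimensional critical cellular automata, \emph{Proc. Lond. Math. Soc.} 126 (2023).
\bibitem{BSU} B.~Bollob\'as, P.~Smith and A.~Uzzell, Monotone cellular automata in a random environment, \emph{Combin. Probab. Comput.} 24 (2015).
\bibitem{CMRT} N.~Cancrini, F.~Martinelli, C.~Roberto and C.~Toninelli, Kinetically constrained spin models, \emph{Probab. Theory Related Fields} 140 (2008).
\bibitem{CLR} J.~Chalupa, P.~L.~Leath and G.~R.~Reich, Bootstrap percolation on a Bethe lattice, \emph{J. Phys. C} 12 (1979).
\bibitem{DRS} B.~Durand, A.~Romashchenko and A.~Shen, Fixed-point tile sets and their applications, \emph{J. Comput. System Sci.} 78 (2012).
\bibitem{GR} P.~G\'acs and J.~Reif, A simple three-dimensional real-time reliable cellular array, \emph{J. Comput. System Sci.} 36 (1988).
\bibitem{Hag} O.~H\"aggstr\"om, Computability of percolation thresholds, in \emph{In and Out of Equilibrium 2}, Birkh\"auser, 2008.
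\bibitem{H} I.~Hartarsky, $\cU$-bootstrap percolation: critical probability, exponential decay and applications, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).
\bibitem{HM} I.~Hartarsky and T.~R.~Mezei, Complexity of 2D bootstrap percolation difficulty: algorithm and NP-hardness, arXiv:1809.01525.
\bibitem{HS} I.~Hartarsky and R.~Szab\'o, Subcritical bootstrap percolation via Toom contours, \emph{Electron. Commun. Probab.} 27 (2022).
\bibitem{PLC} J.~Purcell, Z.~Li and T.~Cubitt, Chaitin phase transition, arXiv:2410.02600.
\bibitem{STT} V.~Salo, G.~Theyssier and I.~T\"orm\"a, Cellular automata and bootstrap percolation, \emph{Theoret. Comput. Sci.} 924 (2022).
\bibitem{Toom} A.~L.~Toom, Stable and attractive trajectories in multicomponent systems, in \emph{Multicomponent Random Systems}, Dekker, 1980.
\end{thebibliography}

\end{document}
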